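\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\KK}{\mathbb K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bG}{\mathbf G}
\newcommand{\bs}{\backslash}
\newcommand{\brac}[1]{\langle #1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
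\DeclareMathOperator{\im}{Im}

\title{Automorphic forms without growth conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Miatello and Wallach conjectured that moderate growth is redundant in the definition of an automorphic form for an irreducible lattice of real rank at least $2$. We prove this for all irreducible lattices in non-simple groups, and for all reductive groups over a number field with at least two Archimedean places. We also prove it for all lattices in $\SL_3(\R)$ and $\SL_3(\C)$. We show that the conjecture is false in general: it fails for $\Sp_{2n}(\Z)$ for every $n\ge 2$. The positive results come from a local theorem of Hartogs type for horoballs.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some notation}
\subsubsection{}
Let $G$ be a connected semisimple real Lie group with finite center and $K$ a maximal compact subgroup. Write $\fg=\fk\oplus\fp$ for the Cartan decomposition and $Z(\fg)$ for the center of the complexified enveloping algebra. Let $X=G/K$, with base point $o$ and distance $d$.

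\subsubsection{}
A smooth complex function $f$ on $G$ will be called \emph{finite} if it is $K$-finite on the right and $Z(\fg)$-finite. It has \emph{moderate growth} if $|f(g)|\le Ce^{c\,d(o,go)}$ for some $C,c$. For a lattice $\Gamma\subset G$, an automorphic form is a finite function on $\Gamma\bs G$ of moderate growth. We use the same words for functions on adelic groups, as in \cite{BJ}.

\subsection{Subject of this article}
We ask whether a finite function on $\Gamma\bs G$ must have moderate growth. The modular $j$-function shows that this can fail in real rank one. Miatello and Wallach \cite{MW} conjectured that it holds whenever $\Gamma$ is irreducible and $G$ has real rank at least $2$. Our first two theorems are positive.

\begin{thm}\label{thm:adelic}
Let $F$ be a number field with at least two Archimedean places, $\A$ its adele ring, and $\bG$ a connected reductive group over $F$. Then every finite function on $\bG(F)\bs\bG(\A)$ is an automorphic form.
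\end{thm}

\begin{thm}\label{thm:lattice}
Suppose that $G$ has no compact factors and that $\Gamma\subset G$ is an irreducible lattice. Assume that $\fg$ is not simple, or that $\fg$ is $\mathfrak{sl}_3(\R)$ or $\mathfrak{sl}_3(\C)$. Then every finite function on $\Gamma\bs G$ has moderate growth.
\end{thm}

The third theorem disproves the conjecture, even for $K$-invariant functions.

\begin{thm}\label{thm:Sp}
Let $n\ge 2$.

(i) There is a finite function on $\Sp_{2n}(\Z)\bs\Sp_{2n}(\R)$ that does not have moderate growth. It can be chosen to be an eigenfunction of $Z(\fg)$ with one-dimensional $K$-type.

(ii) For some subgroup $\Gamma$ of finite index in $\Sp_{2n}(\Z[i])$, there is a $K$-invariant eigenfunction of $Z(\fg)$ on $\Gamma\bs\Sp_{2n}(\C)$ that does not have moderate growth.
\end{thm}

We do not settle the question for the other simple groups of higher rank. In particular, we leave open the case of $\SL_n(\Z)$ for $n\ge4$.

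\subsection{Motivation}
Our starting point is Wang's article \cite{W}. It inverts the Radon transform on spaces defined by $K$-finiteness and a support condition, with no restriction on growth, and the theorem is the same over Archimedean and non-Archimedean fields. It was written for use in \cite{DW}, where the basic global space consists of all smooth $K$-finite functions on the automorphic quotient, again with no restriction on growth. Such spaces are natural over a function field, where the definition of an automorphic form needs no growth condition \cite[\S5]{BJ}. The authors of \cite{DW} warn that they are less satisfactory over a number field. Theorem~\ref{thm:adelic} says that, as far as $Z(\fg)$-finite vectors are concerned, the discrepancy is confined to $\Q$ and the imaginary quadratic fields. The inversion formulas of \cite{W} are not used in the proofs.

For holomorphic forms, automatic moderate growth is the Koecher principle \cite{Ko}. Andreotti and Grauert \cite{AG} and Borel \cite{B2} explained it by the pseudoconcavity of arithmetic quotients. Our proof carries their point of view over to functions that are not holomorphic.

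For general finite functions, Miatello and Wallach proved their conjecture for groups of type $\mathrm{SO}(n,1)$ over number fields. Miller and Trinh \cite{MT} studied $K$-invariant eigenfunctions for $\SL_3(\Z)$ with eigenvalues in general position. They obtained the conjecture under extra hypotheses, such as absolute convergence of the Fourier expansion. Theorem~\ref{thm:lattice} removes all of these hypotheses.

We borrow several techniques. Applying a maximum principle to Taylor coefficients is Hartogs' device. The convexity condition in \S\ref{sect:max} is modeled on H\"ormander's condition for Carleman estimates \cite[Ch.~VIII]{H}, and we formulate it with the relaxed limits of \cite{BP}. Poincar\'e series with exponentially growing seeds were used in rank one in \cite{Ni,MW}. Our seeds are built from Fourier--Jacobi coefficients, whose relation to the Klingen parabolic was exploited in \cite{KS}.

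\subsection{Structure of the article}
In \S\ref{sect:recall} we fix notation and state the local result, Theorem~\ref{thm:local}. It bounds a finite function at a point of a horosphere by its values strictly outside the horoball.

In \S\ref{sect:max} we prove a maximum principle for exponential growth rates of solutions (Proposition~\ref{prop:max}). From it we deduce Theorem~\ref{thm:local} in \S\ref{sect:hartogs}.

Theorems~\ref{thm:adelic} and \ref{thm:lattice} are proved in \S\ref{sect:global} using reduction theory. Theorem~\ref{thm:Sp} is proved in \S\ref{sect:Sp}, which is independent of \S\S\ref{sect:max}--\ref{sect:global}.

\section{Recollections on symmetric spaces}\label{sect:recall}

\subsection{Gradients and Hessians}
Let $\brac{\,,}$ be a positive multiple of the Killing form on $\fp$, defining the metric on $X$. We extend it and all quadratic forms on $\fp$ bilinearly to $\fp_\C$, and write $|\cdot|$ for the Hermitian norm. A polynomial $p$ on $\fp_\C$ defines a constant coefficient operator $p(\partial)$ on $\fp$ by $p(\partial)e^{\brac{\xi,Z}}=p(\xi)e^{\brac{\xi,Z}}$.

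For a smooth real function $\psi$ on $X$, the \emph{gradient} $u\in\fp$ and the \emph{Hessian} $S$ of $\psi$ at $g\in G$ are defined by
\[ \psi(g\exp Z\cdot o)=\psi(go)+\brac{u,Z}+\tfrac12S(Z)+O(|Z|^3),\qquad Z\in\fp. \]

\subsection{Horofunctions}
For a unit vector $u\in\fp$, put
\[ b_u(x)=\lim_{t\to\infty}\bigl(t-d(x,\exp(tu)o)\bigr). \]
This function is continuous in $(u,x)$. If $G=NAK$ is an Iwasawa decomposition for which $u\in\fa$ is dominant, then $b_u(nao)=\brac{u,\log a}$. The gradient of $b_u$ at $1$ is $u$, and its Hessian is $-B_u$, where
\[ B_u(Z)=\brac{\,|\ad u|\,Z,Z}. \]
Here $|\ad u|$ is the nonnegative square root of $(\ad u)^2$ on $\fp$. Thus for $t\in\fp_\C$ we have $B_u(t,\bar t)>0$ unless $[u,t]=0$.

\subsection{Invariant systems}\label{sect:systems}
Let $I$ be the space of $K$-invariant polynomials on $\fp_\C$ without constant term. They have no linear term either, and their common zeros are the nilpotent elements of $\fp_\C$.

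Fix a finite-dimensional unitary representation $(\tau,E)$ of $K$ and a linear map $p\mapsto C_p$ from $I$ to $\operatorname{End}E$. A \emph{solution} on an open set $U\subset X$ is a smooth $E$-valued function $\Phi$ on the preimage of $U$ in $G$ such that $\Phi(gk)=\tau(k)^{-1}\Phi(g)$ and
\begin{equation}\label{eqn:system}
 p(\partial_Z)\,\Phi(g\exp Z)\big|_{Z=0}=C_p\Phi(g)\qquad\text{for all }p\in I.
\end{equation}
The norm $|\Phi|$ is a function on $U$. Left translates of solutions are solutions.

\begin{lem}\label{lem:system}
Every finite function $f$ on $\Gamma\bs G$ is a coordinate of a left $\Gamma$-invariant solution on $X$ of some system \eqref{eqn:system}.
\end{lem}
\begin{proof}
By Harish-Chandra's theorem \cite[\S3.4]{Wal}, the $(\fg,K)$-module generated by $f$ is admissible. Let $V$ be a finite sum of its $K$-isotypic components containing $f$. Put $E=V^*$ and $\Phi(g)(v)=v(g)$. The left side of \eqref{eqn:system} is given by the symmetrization of $p$. This lies in $U(\fg)^K$, so it preserves $V$.
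\end{proof}

\subsubsection{}
For $p(\xi)=\brac{\xi,\xi}$, equation \eqref{eqn:system} is elliptic with analytic coefficients. We call it the Laplace equation. It follows that solutions are real analytic, and that the solutions on $U$ form a Fr\'echet space under locally uniform convergence.

Fix $u\in\fp$. If $\Phi$ is a solution on $U$, then so are its Taylor coefficients
\begin{equation}\label{eqn:taylor}
 \Phi_j(g)=\frac1{j!}\frac{d^j}{dt^j}\Phi(\exp(tu)g)\Big|_{t=0}.
\end{equation}
By the interior analytic estimates \cite{MN}, each compact set $D\subset U$ has a constant $C_D$, \emph{independent of $\Phi$}, such that
\begin{equation}\label{eqn:analytic}
 \limsup_{j\to\infty}\ \frac1j\log\sup_D|\Phi_j|\le C_D.
\end{equation}

\subsection{The local theorem}\label{sect:good}
Until the end of \S\ref{sect:hartogs} we are in one of two cases.

\smallskip
\emph{Case I.} A decomposition into ideals $\fg=\fg_1\oplus\fg_2$ is given. A unit vector $u\in\fp$ is \emph{good} if both of its components are nonzero.

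\emph{Case II.} $\fg$ is $\mathfrak{sl}_3(\R)$ or $\mathfrak{sl}_3(\C)$. Every unit vector $u\in\fp$ is \emph{good}.

\begin{thm}\label{thm:local}
Let $u$ be good. There are a compact set $D\subset\{b_u<0\}$ and a constant $C$ such that
\[ |\Phi|(o)\le C\sup_D|\Phi| \]
for every solution $\Phi$ on $X$.
\end{thm}

The values of $\Phi$ inside the horoball do not appear on the right. This is what will allow us to dispense with any a priori bound on growth. The theorem is proved in \S\ref{sect:hartogs}.

\section{A maximum principle}\label{sect:max}

\subsection{Statement}
Let $\Phi_j$ be any sequence of solutions on an open set $U$, and let $h_j\to0$ be positive numbers. Put
\begin{equation}\label{eqn:phi}
 \varphi(x)=\limsup_{j\to\infty,\ y\to x}h_j\log|\Phi_j|(y).
\end{equation}
We assume that $\varphi<+\infty$ everywhere. The function $\varphi$ is upper semicontinuous.

\begin{prop}\label{prop:max}
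For every compact set $\mathcal U$ of good vectors there is $\epsilon>0$, independent of $\Phi_j$ and $h_j$, with the following property. Let $\psi$ be a smooth real function near $g_0o\in U$. Suppose that its gradient $u$ at $g_0$ lies in $\mathcal U$ and that its Hessian $S$ at $g_0$ satisfies
\begin{equation}\label{eqn:concave}
 S(Z)\le-B_u(Z)+\epsilon|Z|^2\qquad\text{for all }Z\perp u.
\end{equation}
Then $\varphi-\psi$ does not have a finite local maximum at $g_0o$.
\end{prop}

Nothing is assumed about $S$ in the direction of $u$. The proof takes up the rest of this section. We rescale near a supposed maximum to obtain a solution of constant coefficient equations, and then apply one of the following two lemmas.

\subsection{Two Liouville lemmas}

\begin{lem}\label{lem:first}
Let $W$ be a smooth function on $\fp$ with $|W(Z)|\le Ce^{S(Z)/2+C|Z|}$. Suppose that $(\partial_t+c)W=0$, where $c\in\C$, $t\in\fp_\C$ and $S(t,\bar t)<0$. Then $W=0$.
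\end{lem}
\begin{proof}
Fix $Z$. The function $z\mapsto e^{cz}W(Z+zt+\bar z\bar t)$ is antiholomorphic on $\C$, so the logarithm of its modulus is subharmonic. The mean of this logarithm over $|z|=r$ is at most $r^2S(t,\bar t)+O(r)$, which tends to $-\infty$. Hence $W(Z)=0$.
\end{proof}

\begin{lem}\label{lem:second}
Given $c>0$ and $m$, there is $\epsilon_0>0$ with the following property. Let $W(x,y)$ be a smooth function on $\R\times\R^m$, each of whose derivatives is $O(e^{-cx^2+\epsilon_0|y|^2})$. Suppose that
\[ \bigl(\partial_x^2+A_1(\partial_y)\partial_x+A_2(\partial_y)\bigr)W=0, \]
where $\deg A_i\le i$ and the coefficients of the terms of degree $i$ in $A_i$ have modulus at most $1/c$. Then $W=0$.
\end{lem}
\begin{proof}
For $z\in\C$ and $y\in\C^m$ put
\[ \widehat W(z,y)=\iint W(x,y')\,e^{-zx-2\epsilon_0\sum_i(y_i-y'_i)^2}\,dx\,dy'. \]
This entire function determines $W$. It is $O(e^{|z|^2/4c+2\epsilon_0|y|^2})$, and it satisfies
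\[ \widehat W=-z^{-1}A_1(\partial_y)\widehat W-z^{-2}A_2(\partial_y)\widehat W. \]
Let $\mu_z(r)$ be the supremum of $|\widehat W(z,\cdot)|$ on the complex ball of radius $r$. By Cauchy's estimates there is $C_1=C_1(c,m)$ such that
\[ \mu_z(r)\le e^{-1}\mu_z(r+C_1/|z|) \]
for all $r$ and all large $|z|$. Indeed, the terms of lower degree in $A_1,A_2$ contribute only $O(1/|z|)$ to the factor. Iterating $\lceil|z|^2/c\rceil$ times, we get for fixed $r$
\[ \log\mu_z(r)\le\Bigl(-\frac1c+\frac1{4c}+\frac{2\epsilon_0C_1^2}{c^2}\Bigr)|z|^2+O(|z|). \]
For $\epsilon_0=c/(4C_1^2)$ this tends to $-\infty$. Liouville's theorem in $z$ gives $\widehat W=0$.
\end{proof}

\subsection{The rescaled limit}
Put $s_j=h_j^{1/2}$. Let $\psi$ be any smooth real function with gradient $u$ and Hessian $S$ at $g_0$.

\begin{lem}\label{lem:limit}
Suppose that $\varphi-\psi$ has a finite local maximum at $g_0o$. After passing to a subsequence, there are a sequence $\xi_j\to\xi$ in $\fp_\C$ with $\re\xi=u$ and a nonzero smooth function $W:\fp\to\C$ with the following properties.

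(i) For some $C$, every derivative of $W$ is $O(e^{S(Z)/2+C|Z|})$.

(ii) Let $p_j$ be a bounded sequence in a finite-dimensional subspace of $I$, and let $\lambda_j\ge h_j$. If the polynomials $\zeta\mapsto\lambda_j^{-1}p_j(\xi_j+s_j\zeta)$ converge to $q$ along a subsequence, then $q(\partial)W=0$.
\end{lem}

\begin{proof}
We may assume that $g_0=1$. Adding a constant and $d(o,\cdot)^4$ to $\psi$, we may also assume that the maximum is strict and equal to $0$. We use the chart $x\mapsto\exp x\cdot o$ on a small closed ball $B\subset\fp$, and put $n=\dim\fp$.

\emph{Step 1: choosing a frequency.}
Let $v_j(x)$ be $\Phi_j(\exp x)e^{-\psi(x)/h_j}$ divided by its supremum norm on $B$. Pass to a subsequence along which $h_j$ times the logarithm of this supremum tends to $0$. As the maximum is strict, $v_j$ is exponentially small in $1/h_j$ outside any given neighborhood of $0$.

Let $\chi$ be a cutoff function supported in the interior of $B$ and equal to $1$ near $0$. Interior estimates for the Laplace equation on balls of radius $h_j$ give $\partial^\alpha(\chi v_j)=O(h_j^{-|\alpha|})$. For $x,Y\in\fp$ put
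\[ T_j(x,Y)=s_j^{-n}\int(\chi v_j)(y)\,e^{-|y-x|^2/2h_j-i\brac{Y,y-x}/h_j}\,dy. \]
Integration by parts shows that $T_j=O((1+|Y|)^{-2n-2})$, uniformly in $j$ and $x$. Let $m_j$ be the maximum of $|T_j|$, attained at $(x_j,Y_j)$. By Fourier inversion,
\[ |\chi v_j(x)|\le Cs_j^{-n}\int|T_j(x,Y)|\,dY\le C's_j^{-n}m_j^{1/2}. \]
Hence $m_j\ge c\,h_j^n$. Since $T_j$ is exponentially small for $x$ away from $0$, it follows that $x_j\to0$.

Now set
\[ w_j(z)=m_j^{-1}(\chi v_j)(x_j+s_jz)\,e^{-i\brac{Y_j,z}/s_j}. \]
By the choice of $m_j$, the integral of $w_j$ against any translated and modulated Gaussian $e^{-|z-z_0|^2/2-i\brac{\eta,z}}$ has norm at most $1$. The norm equals $1$ for $z_0=\eta=0$. The inversion formula for such integrals \cite[Ch.~1]{Fo} shows that the $w_j$ are bounded in the space of tempered distributions. So a subsequence converges there to some $w\ne0$.

The sequence $Y_j$ is bounded. Otherwise, pass to a subsequence with $|Y_j|\to\infty$ and write the Laplace equation in terms of $w_j$. This replaces $h_j\partial_x$ by $\nabla\psi+iY_j+s_j\partial_z$. After multiplication by $h_j^2/|Y_j|^2$, the operator converges to multiplication by $-1$, with coefficients converging in $C^\infty$ on bounded sets. This would force $w=0$.

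\emph{Step 2: moving the origin.}
Let $g_j=\exp x_j$. Write $g_j\exp Z\in\exp(\kappa_j(Z))K$ with $\kappa_j(Z)\in\fp$. Then $\kappa_j$ tends to the identity in $C^\infty$ near $0$, and the $K$-component tends to $1$. Let $u_j$ be the gradient of $\psi$ at $g_j$, and put
\[ \xi_j=u_j+i\,\kappa_j'(0)^TY_j. \]
We may assume that $\xi_j\to\xi$, and then $\re\xi=u$. Expand $\psi$ and $\kappa_j$ to second order, noting that $\kappa_j''(0)\to0$. We find that for suitable constants $\mu_j$ the functions
\[ W_j(Z)=\mu_j\,e^{-\brac{\xi_j,Z}/s_j}\,\Phi_j(g_j\exp(s_jZ)) \]
converge as distributions to $W_\infty=e^{S/2}w\ne0$.

\emph{Step 3: the limit equations.}
For small $Z,Z'\in\fp$ we have
\[ \exp Z\exp Z'=\exp\bigl(Z+Z'+\rho(Z,Z')\bigr)\,k(Z,Z') \]
with $\rho\in\fp$ and $k\in K$. Since $[\fp,\fp]\subset\fk$, the function $\rho$ vanishes to third order at the origin. Write $\rho_j$ and $k_j$ for the values of $\rho$ and $k$ at $(s_jZ,s_jZ')$. For $p\in I$ homogeneous of degree $m$, equation \eqref{eqn:system} at $g_j\exp(s_jZ)$ becomes
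\begin{multline}\label{eqn:rescaled}
 p(\xi_j+s_j\partial_{Z'})\Bigl[\tau(k_j)^{-1}e^{\brac{\xi_j,\rho_j}/h_j}\,W_j\bigl(Z+Z'+\rho_j/s_j\bigr)\Bigr]_{Z'=0}\\
 =h_j^mC_pW_j(Z).
\end{multline}
On bounded sets, $\rho_j/h_j\to0$ and $k_j\to1$ in $C^\infty$.

In the situation of (ii), add the equations \eqref{eqn:rescaled} for the homogeneous components of $p_j$ and divide by $\lambda_j$. The left side is a differential operator applied to $W_j$, and its coefficients converge in $C^\infty$ on bounded sets to those of $q(\partial)$. The right side tends to $0$, because $m\ge2$ and $\lambda_j\ge h_j$. Hence $q(\partial)W_\infty=0$.

Finally, let $W$ be a nonzero coordinate of the convolution of $W_\infty$ with a suitable compactly supported smooth function. It satisfies the same equations. It satisfies (i) because $w$ is tempered.
\end{proof}

\subsubsection{}\label{sss:constant}
Since $W\ne0$, no limit $q$ in (ii) is a nonzero constant. Taking $p_j=p$ and $\lambda_j=1$, we see that $\xi$ is nilpotent. In particular $\xi=u+iY$ with $Y\perp u$ and $|Y|=|u|$.

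More generally, suppose that the nonconstant coefficients of $p_j(\xi_j+s_j\zeta)$ are $O(\lambda_j)$. Then so is the constant coefficient, for otherwise we could divide by its modulus and obtain a nonzero constant limit. We use this remark below without comment, passing to subsequences as needed.

\subsection{Proof of Proposition~\ref{prop:max} in Case I}
Suppose that there is a finite local maximum, and apply Lemma~\ref{lem:limit}. Write $u=u^1+u^2$ and $\xi=\xi^1+\xi^2$ according to the decomposition of $\fg$. Each $\xi^a$ is nilpotent with real part $u^a\ne0$, so $\brac{\xi^a,u}=|u^a|^2$. Moreover $[u^a,\xi^a]\ne0$. Otherwise the real and imaginary parts of $\xi^a$ would commute, and $\xi^a$ would be semisimple.

Apply (ii) to the invariants $\frac12\brac{\zeta^a,\zeta^a}$ with $\lambda_j=s_j$. We obtain equations $(\partial_{\xi^a}+c_a)W=0$ for $a=1,2$. Thus $(\partial_t+c)W=0$ for some $c$, where
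\[ t=\frac{\xi^1}{|u^1|^2}-\frac{\xi^2}{|u^2|^2}. \]
We have $\brac{t,u}=0$ and $[u,t]\ne0$.

The nilpotent elements $\xi$ with $\re\xi\in\mathcal U$ form a compact set. So there is $\epsilon>0$, depending only on $\mathcal U$, such that $B_u(t,\bar t)>\epsilon|t|^2$. Then \eqref{eqn:concave} gives $S(t,\bar t)<0$, and Lemma~\ref{lem:first} gives $W=0$. This is a contradiction. \qed

\subsection{Proof of Proposition~\ref{prop:max} in Case II}
Here $\fp$ is the space of traceless real symmetric or Hermitian $3\times3$ matrices, and we take $\brac{\xi,\zeta}=\tr(\xi\zeta)$. Conjugation on $\fp_\C$ is the Hermitian adjoint $\xi\mapsto\xi^*$. Put
\[ P_2(\xi)=\tfrac12\tr\xi^2,\qquad P_3(\xi)=\tfrac13\tr\xi^3. \]

Suppose that $\xi^2=0$ and $|\re\xi|=1$. Then $\xi$ has rank one, with image orthogonal to that of $\xi^*$. So after conjugating by $K$ we have
\begin{equation}\label{eqn:minimal}
 \re\xi=\operatorname{diag}(\sigma,0,-\sigma),\qquad\sigma=2^{-1/2},
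\end{equation}
and the second row and column of $\xi$ vanish.

\begin{lem}\label{lem:T}
Let $\mathcal T$ be the set of pairs $(\xi,t)$ of nilpotent elements of $\fp_\C$ such that $|\re\xi|=|t|=1$ and either $\xi^2=0$ or $t\in\C\xi+\C\xi^2$. There is $\epsilon_1>0$ such that $B_{\re\xi}(t,\bar t)>\epsilon_1$ on $\mathcal T$.
\end{lem}
\begin{proof}
The set $\mathcal T$ is compact, so it suffices to show that $t$ does not commute with $\re\xi$. If $\xi^2=0$, this follows from \eqref{eqn:minimal}, since a nonzero nilpotent matrix is not diagonal. Suppose that $t$ is a polynomial in $\xi$ and commutes with $\re\xi$. Then it commutes with $\xi^*$, hence with $t^*$. A normal nilpotent matrix is zero.
\end{proof}

\subsubsection{}
Suppose that there is a finite local maximum, and apply Lemma~\ref{lem:limit}. Taking $p_j=P_2$ and $\lambda_j=s_j$ gives an equation
\begin{equation}\label{eqn:CR}
 (\partial_u+i\partial_Y+c_0)W=0.
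\end{equation}
Since $\brac{\xi_j,u}\to1$, there is a bounded sequence $a_j\in\C$ such that the gradient $t_j$ of
\[ p_j=P_3-a_jP_2 \]
at $\xi_j$ satisfies $\brac{t_j,u}=0$. We may assume that either $|t_j|/s_j\to\infty$ or $t_j=O(s_j)$.

\subsubsection{The case $|t_j|/s_j\to\infty$}
We may assume that $t_j/|t_j|\to t$. The maps
\[ \zeta\mapsto\Bigl(\frac{P_2(\xi_j+s_j\zeta)}{s_j},\ \frac{p_j(\xi_j+s_j\zeta)}{s_j|t_j|}\Bigr) \]
converge to an affine map $\zeta\mapsto(c_0+\brac{\xi,\zeta},\,c_1+\brac{t,\zeta})$. In particular $(\partial_t+c_1)W=0$.

The affine map is onto $\C^2$, because $\brac{\xi,u}=1$, $\brac{t,u}=0$ and $t\ne0$. Hence for large $j$ the maps have zeros $\zeta_j$ that form a bounded sequence. The matrices $\xi'_j=\xi_j+s_j\zeta_j$ are nilpotent. The gradient of $p_j$ at $\xi_j'$ is
\[ \xi_j'^{\,2}-a_j\xi'_j=t_j+O(s_j). \]
Dividing by $|t_j|$ and passing to the limit, we get $(\xi,t)\in\mathcal T$. If $\epsilon\le\epsilon_1$, then \eqref{eqn:concave} and Lemma~\ref{lem:T} give $S(t,\bar t)<0$. This contradicts Lemma~\ref{lem:first}.

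\subsubsection{The case $t_j=O(s_j)$}
In the limit $\xi^2=a\xi$ with $a=\lim a_j$. Since $\xi$ is nilpotent and nonzero, $a=0$ and $\xi^2=0$. Taking $\lambda_j=h_j$, we obtain $q(\partial)W=0$, where
\[ q(\zeta)=\tr(\xi\zeta^2)+(\text{terms of degree}\le1). \]
Use \eqref{eqn:CR} to eliminate $\partial_u$. This gives a second order equation for the restriction of $W$ to the hyperplane $u^\perp$. Its principal symbol is $Q(\zeta)=\tr(\xi\tilde\zeta^2)$, where $\tilde\zeta=\zeta-i\brac{Y,\zeta}u$. The coefficients of $Q$ are bounded by an absolute constant.

Choose coordinates as in \eqref{eqn:minimal}, and let $e=(E_{12}+E_{21})/\sqrt2$, where the $E_{ab}$ are matrix units. Then $e$ is a unit vector orthogonal to $u$ and $Y$, and
\[ \re Q(e)=\sigma/2,\qquad |\ad u|\,e=\sigma e. \]
Write $Z\in u^\perp$ as $xe+y$ with $y\perp e$. By \eqref{eqn:concave} and Lemma~\ref{lem:limit}(i), every derivative of $W$ is $O(e^{-\sigma x^2/2+\epsilon|Z|^2})$ on $u^\perp$.

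If $\epsilon$ is less than an absolute constant, Lemma~\ref{lem:second} now shows that $W=0$ on $u^\perp$. By \eqref{eqn:CR}, on each affine plane parallel to $u$ and $Y$ the function $W$ is an exponential times a holomorphic function. It vanishes on a line in that plane, so $W=0$. This contradiction completes the proof of Proposition~\ref{prop:max}. \qed

\section{Estimates across a horosphere}\label{sect:hartogs}

\subsection{Proof of Theorem~\ref{thm:local}}
Choose a compact neighborhood $\mathcal U$ of $u$ in the set of good vectors, and let $\epsilon$ be as in Proposition~\ref{prop:max}. Put
\[ U=\{b_u<0\},\qquad\nu=b_u+\tfrac\epsilon4\,d(o,\cdot)^2. \]
By continuity there is $r>0$ with the following property: at every point $\exp Z$ with $|Z|\le r$, the function $\nu$ divided by the length of its gradient there satisfies the hypotheses of Proposition~\ref{prop:max}. The same then holds for $\beta\circ\nu$ whenever $\beta$ is smooth with $\beta'>0$, because \eqref{eqn:concave} involves only tangential directions.

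Let $\delta_0=\epsilon r^2/4$. The set $\{b_u\ge-\delta_0,\ \nu\le0\}$ lies in the ball of radius $r$ about $o$. Its part $\Sigma$ on which $b_u=-\delta_0$ is a compact subset of $U$. Let $C_0$ be the constant in \eqref{eqn:analytic} for a compact neighborhood of $\Sigma$ in $U$. Choose
\[ 0<\delta<\min(\delta_0,\ e^{-C_0},\ 4/\epsilon), \]
and put $g_1=\exp(-\delta u)$ and $x_1=g_1o$. Then $b_u(x_1)>-\delta_0$ and $\nu(x_1)<0$.

\begin{lem}\label{lem:radius}
For every solution $\Phi$ on $U$, with Taylor coefficients $\Phi_j$ as in \eqref{eqn:taylor}, the series $\sum_j\Phi_j(g_1)t^j$ has radius of convergence at least $e^{-C_0}$.
\end{lem}
\begin{proof}
Define $\varphi$ by \eqref{eqn:phi} with $h_j=1/j$. By \eqref{eqn:analytic}, $\varphi$ is locally bounded above on $U$ and $\varphi\le C_0$ on $\Sigma$. It suffices to show that $\varphi(x_1)\le C_0$.

Suppose not. Let $t_1=\nu(x_1)/2$. The set $D_1=\{b_u\ge-\delta_0,\ \nu\le t_1\}$ is a compact subset of $U$ containing $x_1$. Choose a smooth positive function $\beta$ with $\beta'>0$ such that
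\[ \beta(\nu(x_1))<\varphi(x_1)-C_0,\qquad\beta(t_1)>\sup_{D_1}\varphi-C_0. \]
Then $\varphi-\beta\circ\nu$ exceeds $C_0$ at $x_1$, and it is at most $C_0$ on the boundary of $D_1$. So it has a finite maximum at an interior point. Divide $\varphi$, $h_j$ and $\beta\circ\nu$ by the length of the gradient of $\beta\circ\nu$ at that point. We obtain a contradiction with Proposition~\ref{prop:max}.
\end{proof}

The linear maps $\Phi\mapsto\sum_{j\le N}\delta^j\Phi_j(g_1)$ are continuous on the Fr\'echet space of solutions on $U$. By Lemma~\ref{lem:radius} they converge pointwise as $N\to\infty$. By the Banach--Steinhaus theorem the limit is continuous, so it is bounded by $C\sup_D|\Phi|$ for some compact $D\subset U$.

If $\Phi$ is a solution on all of $X$, then $t\mapsto\Phi(\exp(tu)g_1)$ is analytic on $\R$. Hence the limit equals $\Phi(1)$. This proves Theorem~\ref{thm:local}. \qed

\subsection{Iteration}

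\begin{cor}\label{cor:iterate}
Let $\mathcal U$ be a compact set of good vectors and let $L>0$. There are constants $C,R$ such that
\[ |\Phi|(x)\le C\sup\{|\Phi|(y)\mid d(x,y)\le R,\ b_u(y)\le b_u(x)-L\} \]
for all $u\in\mathcal U$, all $x\in X$ and all solutions $\Phi$ on $X$.
\end{cor}
\begin{proof}
The set $D$ in Theorem~\ref{thm:local} lies in $\{b_{u'}\le-\delta'\}$ for some $\delta'>0$ and all $u'$ near $u$. By compactness, the assertion holds for $x=o$ and some $L>0$. The group $NA$ attached to $u$ is transitive on $X$ and changes $b_u$ by constants. So the assertion holds for all $x$, with the same constants. Applying it repeatedly makes $L$ as large as we wish.
\end{proof}

\section{Arithmetic quotients}\label{sect:global}

\subsection{Reduction theory}
Let $\bG$ be a connected semisimple group over a number field $F$, with $\fg=\bigoplus_{v\mid\infty}\operatorname{Lie}\bG(F_v)$. Suppose that $\Gamma$ acts on $X$ through an arithmetic subgroup of $\bG$. Put
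\[ r(x)=d(x,\Gamma o). \]
If $\bG$ is anisotropic, then $r$ is bounded and there will be nothing to prove. We assume that $\bG$ is isotropic.

For a minimal $F$-parabolic subgroup, let $P=N_PM_PA_P$ be the rational Langlands decomposition of its group of real points with respect to $o$. Let $H_P:X\to\fa_P\subset\fp$ be the corresponding projection, and $\fa_P^+$ the closed dominant chamber. The map $H_P$ is $1$-Lipschitz, and $b_u=\brac{u,H_P}$ for unit vectors $u\in\fa_P^+$.

We use the following standard facts \cite[\S\S12--16]{B1}. There are a finite set $\mathcal P$ of such subgroups and a constant $C_1$ such that:

\smallskip
(a) $r(x)\le|H_P(x)|+C_1$ for all $x\in X$ and $P\in\mathcal P$;

(b) every $\Gamma$-orbit in $X$ contains a point $x$ such that $H_P(x)$ is within distance $C_1$ of $\fa_P^+$ for some $P\in\mathcal P$;

(c) $b_u(\gamma o)\le C_1$ for all $\gamma\in\Gamma$, $P\in\mathcal P$ and unit vectors $u\in\fa_P^+$.

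\smallskip\noindent
Indeed, (a) holds because $\Gamma\cap N_PM_P$ is cocompact in $N_PM_P$, and (b) holds because finitely many Siegel sets cover $\Gamma\bs X$. For (c), it suffices to treat the edges of $\fa_P^+$. For $u$ on an edge, $b_u(go)$ is a positive multiple of $-\log\|g^{-1}v\|$ for a rational highest weight vector $v$ and a suitable norm. The vectors $\gamma^{-1}v$ are nonzero and lie in a lattice, which gives (c).

\begin{thm}\label{thm:growth}
Suppose that $F$ has at least two Archimedean places, or that $\fg$ is $\mathfrak{sl}_3(\R)$ or $\mathfrak{sl}_3(\C)$. For each system \eqref{eqn:system} there are constants $C,c,R_0$ such that every left $\Gamma$-invariant solution on $X$ satisfies
\[ |\Phi|(x)\le Ce^{c\,r(x)}\sup_{r\le R_0}|\Phi|. \]
\end{thm}
\begin{proof}
If $F$ has at least two Archimedean places, let $\fg_1$ be the summand for one place and $\fg_2$ the sum of the others. The space $\fa_P$ is conjugate to the real span of the cocharacters of a maximal $F$-split torus, embedded diagonally. So each of its nonzero vectors has a nonzero component at every place. Thus in both cases the unit vectors in the chambers $\fa_P^+$, for $P\in\mathcal P$, form a compact set of good vectors. Apply Corollary~\ref{cor:iterate} to this set with $L=4C_1+2$, obtaining constants $C_2$ and $R$.

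Let $x$ be a point with $r(x)$ large. By (b) we may assume that $|H_P(x)-\ell u|\le C_1$, where $\ell\ge0$ and $u\in\fa_P^+$ is a unit vector. By (a) the number $\ell$ is large. Since $b_u$ is $1$-Lipschitz, (c) gives
\[ r(x)\ge b_u(x)-C_1\ge\ell-2C_1. \]

Suppose that $d(x,y)\le R$ and $b_u(y)\le b_u(x)-L$. The component of $H_P(y)$ orthogonal to $u$ has length at most $R+C_1$. The component along $u$ lies between $\ell-C_1-R$ and $\ell+C_1-L$. As $\ell$ is large, it follows that $|H_P(y)|\le\ell+C_1-L+1$. By (a),
\[ r(y)\le\ell+2C_1-L+1\le r(x)-1. \]

Therefore the finite numbers $M(t)=\sup_{r\le t}|\Phi|$ satisfy $M(t)\le\max(C_2,1)\,M(t-1)$ for all large $t$. The threshold does not depend on $\Phi$, and the theorem follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lattice}}
We may assume that $\Gamma$ is not cocompact. By Margulis' arithmeticity theorem \cite[Ch.~IX]{Ma}, its image in the adjoint group is an arithmetic subgroup of an absolutely simple isotropic group $\bG$ over a number field $F$, with $\fg=\bigoplus_{v\mid\infty}\operatorname{Lie}\bG(F_v)$. If $\fg$ is not simple, then $F$ has at least two Archimedean places. Now apply Lemma~\ref{lem:system} and Theorem~\ref{thm:growth}, and note that $r(x)\le d(o,x)$. \qed

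\subsection{Proof of Theorem~\ref{thm:adelic}}
A finite function on $\bG(F)\bs\bG(\A)$ amounts to finitely many finite functions on arithmetic quotients of $\bG(F\otimes\R)^0$. It has moderate growth if each of them does \cite[\S4]{BJ}.

Write $\bG(F\otimes\R)^0=Z^0G$, where $Z^0$ is the connected center and $G$ is the derived group. By $Z(\fg)$-finiteness, each of these functions is a finite sum $\sum_ie_i(z)f_i(g)$. Here the $e_i$ are exponential polynomials on $Z^0$ and the $f_i$ are finite functions on an arithmetic quotient of $G$. The $e_i$ have moderate growth, and so do the $f_i$ by Lemma~\ref{lem:system} and Theorem~\ref{thm:growth}. \qed

\section{$G$ symplectic}\label{sect:Sp}
In this section we prove Theorem~\ref{thm:Sp}. Let $G=\Sp_{2n}(\KK)$, where $\KK$ is $\R$ or $\C$ and $n\ge2$.

\subsection{The Jacobi group}
Let $e_1$ be the first vector of the standard symplectic basis, and let $J=U\rtimes\Sp_{2n-2}(\KK)$ be its stabilizer. Here $U$ is a Heisenberg group. Its center $Z_U$ consists of the transvections along $e_1$ and is central in $J$.

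Let $a_t=\exp(tH)$ multiply $e_1$ by $e^t$ and the dual basis vector by $e^{-t}$, fixing the other basis vectors. Under $\ad H$ we have $\fu=\fu_1\oplus\fu_2$ with eigenvalues $1$ and $2$. Since $K$ is transitive on the unit sphere of $\KK^{2n}$, every $g\in G$ can be written as $ja_tk$ with $j\in J$ and $k\in K$. This expression is unique up to $K_J=K\cap J$, and
\[ t=t(g)=-\log\|g^{-1}e_1\|. \]

\begin{lem}\label{lem:seed}
Let $\Gamma=\Sp_{2n}(\Z)$ if $\KK=\R$, and let $\Gamma$ be a suitable subgroup of finite index in $\Sp_{2n}(\Z[i])$ if $\KK=\C$. There are a character $\chi$ of $K$, trivial on $-1$ and trivial if $\KK=\C$, and an automorphic form $\Theta$ on $\Gamma\bs G$ of $K$-type $\chi$ with the following property. For some nontrivial unitary character $\eta$ of $Z_U$, the Fourier coefficient of $\Theta$ along $Z_U$ has the form
\[ \Theta_\eta(ja_tk)=\phi(j)R_0(t)\chi(k),\qquad R_0(t)=e^{\kappa t}\exp(-ce^{2t}), \]
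with $\kappa,c$ real and $\phi\ne0$. Moreover, the $\chi|K_J$-isotypic part of $U(\fj)\phi$ is $\C\phi$.
\end{lem}
\begin{proof}
Suppose that $\KK=\R$. Let $\Theta$ be the function on $G$ attached to a nonzero holomorphic Siegel cusp form of even weight, and take a nonzero Fourier--Jacobi coefficient. It has the stated form, and $\phi$ is the function on $J$ attached to a holomorphic Jacobi form. Decompose
\[ \fj_\C=\fj^+\oplus(\fk_J\oplus\fu_2)_\C\oplus\fj^- \]
according to the sign of the weights of the center of $K_J=U(n-1)$. Holomorphy means that one of $\fj^\pm$, say $\fj^-$, kills $\phi$. Thus $U(\fj)\phi=U(\fj^+)\phi$, and the weight of $\phi$ occurs only once in this space.

Suppose that $\KK=\C$. Let $\omega$ be the Weil representation of $G$ on the Schwartz space of $\C^n$, let $\varphi_0$ be the $K$-fixed Gaussian, and put
\[ \Theta(g)=\sum_{x\in\Z[i]^n}(\omega(g)\varphi_0)(x). \]
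This is the pullback of the classical theta constant of genus $2n$ along the embedding of the simply connected group $G$ in the metaplectic cover of $\Sp_{4n}(\R)$. So it has moderate growth and is invariant under a subgroup $\Gamma$ of finite index in $\Sp_{2n}(\Z[i])$; see \cite{We}. We take $\Gamma$ inside the principal congruence subgroup of level $4$.

The group $Z_U$ acts on the term indexed by $x$ through a character that determines $x_1^2$. Let $\Theta_\eta$ be the sum of the terms with $x_1=\pm1$. The two signs contribute equally, since $\omega(g)\varphi_0$ is even. The element $a_t$ rescales $x_1$, which gives the factor $R_0$. The group $J$ acts on functions on the hyperplane $x_1=1$ by the Schr\"odinger--Weil representation. So $U(\fj)\phi$ is a quotient of the Fock module $\bigoplus_{m\ge0}\operatorname{Sym}^m(\C^{2n-2})$. The invariants of $K_J=\Sp(n-1)$ in this module form the line $m=0$.
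\end{proof}

\subsection{A growing eigenfunction}
For a smooth function $R$ on $\R$, define
\[ f_R(ja_tk)=\phi(j)R(t)\chi(k). \]
This function is left invariant under $\Gamma_J=\Gamma\cap J$.

\begin{lem}\label{lem:radial}
Each $z\in Z(\fg)$ acts by $zf_R=f_{D_zR}$, where $D_z$ is an ordinary differential operator whose coefficients are polynomials in $e^t$. For the suitably normalized Casimir element $\Omega$,
\[ D_\Omega=\partial_t^2-2\varrho\,\partial_t-c_0-c_1e^{2t}-c_2e^{4t} \]
with $\varrho>0$, $c_0,c_1\in\C$ and $c_2>0$.
\end{lem}
\begin{proof}
We have $\fg=\fj+\R H+\fk$, so $z\in U(\fj)\,\C[H]\,U(\fk)$. Hence $j\mapsto(zf_R)(ja_t)$ is a finite sum of terms $e^{mt}R^{(i)}(t)\phi_{m,i}(j)$ with $m\ge0$ and $\phi_{m,i}\in U(\fj)\phi$. This sum transforms by $\chi$ under $K_J$. Projecting to the $\chi$-isotypic part and using Lemma~\ref{lem:seed} gives the first assertion.

Normalize the Killing form so that $H$ has length $1$, and let $\theta$ be the Cartan involution. Let $X_i$ be a basis of $\fu$, adapted to $\fu_1\oplus\fu_2$, with $\brac{X_i,\theta X_l}=-\delta_{il}$. Then
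\[ \Omega=H^2-2\varrho H+\Omega'+2\sum_iX_i^2-2\sum_iX_i(X_i+\theta X_i). \]
Here $2\varrho=\tr(\ad H|\fu)$, and $\Omega'$ is the Casimir element of the orthogonal complement of $H$ in its centralizer.

The element $\Omega'$ contributes a constant. If $X_i\in\fu_1$, then $d\chi(X_i+\theta X_i)=0$, because some element of $K$ conjugates $X_i$ to $-X_i$. At $ja_t$, a vector in $\fu_m$ acts on $\phi$ with the factor $e^{mt}$. So the last two sums contribute multiples of $e^{2t}$ and $e^{4t}$. The multiple of $e^{4t}$ comes from $2\sum_{X_i\in\fu_2}X_i^2$. It is negative because $\eta$ is unitary and nontrivial.
\end{proof}

\subsubsection{}
For large real $s$, put
\[ x=\sqrt{c_2}\,e^{2t},\qquad b=s-\varrho+1,\qquad a=\frac b2+\frac{c_1}{4\sqrt{c_2}}, \]
and define
\[ R_s(t)=e^{st}e^{-x/2}\,{}_1F_1(a;b;x). \]
Kummer's equation gives $D_\Omega R_s=(s^2-2\varrho s-c_0)R_s$.

The exponents of this equation at $t=-\infty$ are $s$ and $2\varrho-s$. So $R_s$ spans the solutions that are $O(e^{st})$ as $t\to-\infty$. Each $D_zR_s$ is such a solution. Therefore $f_s:=f_{R_s}$ is an eigenfunction of $Z(\fg)$.

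Since $\re a>0$, we have ${}_1F_1(a;b;x)\sim\frac{\Gamma(b)}{\Gamma(a)}x^{a-b}e^x$ as $x\to+\infty$. Hence
\begin{equation}\label{eqn:blowup}
 |R_s(t)|\ge\exp\bigl(\tfrac13\sqrt{c_2}\,e^{2t}\bigr)\qquad\text{for large }t.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:Sp}}
Consider the Poincar\'e series
\[ f(g)=\sum_{\gamma\in\Gamma_J\bs\Gamma}f_s(\gamma g). \]
Its terms are indexed by distinct nonzero lattice vectors $v=\gamma^{-1}e_1$, and $e^{-t(\gamma g)}=\|g^{-1}v\|$.

The number $\Theta_\eta(\gamma g)$ is a weighted average of the values $\Theta(\gamma^{-1}z\gamma g)$, with $z$ in a fixed compact subset of $Z_U$. The transvection $\gamma^{-1}z\gamma$ has norm $O(\|v\|^2)$. So $|\Theta_\eta(\gamma g)|\le C(\|v\|^2\|g\|)^N$, with $N$ independent of $s$. Also $f_s=\Theta_\eta\cdot(R_s/R_0)\circ t$. Thus, for any $t_0$, the terms with $t(\gamma g)\le t_0$ satisfy
\begin{equation}\label{eqn:terms}
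 |f_s(\gamma g)|\le C(\|v\|^2\|g\|)^N\|g^{-1}v\|^{\kappa-s}\le C\|g\|^{N+s-\kappa}\|v\|^{2N+\kappa-s},
\end{equation}
where $C$ depends on $s$ and $t_0$.

Fix $s$ so large that the right side is summable over the lattice. On a compact set, all but finitely many terms have $t(\gamma g)\le0$. So the series converges locally uniformly. Its sum is $\Gamma$-invariant, has $K$-type $\chi$, and is an eigenfunction of $Z(\fg)$ in the sense of distributions. It is smooth by ellipticity.

Now fix $j\in J$ with $\phi(j)\ne0$, and take $g=ja_t$ with $t\ge0$. If $v\notin\KK e_1$, then $\|g^{-1}v\|$ is at least the distance from $j^{-1}v$ to the line $\KK e_1$. This distance is bounded below independently of $v$. By \eqref{eqn:terms}, the sum of these terms is $O(e^{Ct})$.

The remaining vectors are $v=\pm e_1$ if $\KK=\R$, and $v=e_1$ if $\KK=\C$. Each contributes $\phi(j)R_s(t)$. By \eqref{eqn:blowup}, the function $f$ does not have moderate growth. \qed

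\begin{rem}
For $\KK=\R$ the function $\phi$ is bounded. So $f_s$ is bounded on each set $\{t(g)\le t_0\}$, while it grows doubly exponentially in $t$. Hence the estimate of Theorem~\ref{thm:local} is false for $\Sp_{2n}(\R)$ when $u$ is the direction of a long root. The restrictions in \S\ref{sect:good} therefore cannot be replaced by a condition on the real rank.
\end{rem}

\end{document}
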